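\documentclass[reqno]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand\bR{\mathbb{R}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cR{\mathcal{R}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ip}[1]{\langle#1\rangle}
\newcommand{\norm}[1]{\lVert#1\rVert}

\begin{document}
\title{Periodic billiard trajectories and Weyl's two-term law in convex planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider billiards in a bounded planar Lipschitz domain whose boundary is covered, up to a null set, by countably many $C^2$ curves.
All convex domains and all $C^2$ domains are of this kind.
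We show that if periodic trajectories fill a set of positive measure in such a domain, then some $C^\infty$ domain has an open set of periodic trajectories.
Combined with the recent proof of Ivrii's conjecture for smooth planar domains, this extends the conjecture to the whole class, for all periods.
We deduce the two-term Weyl law for the Dirichlet eigenvalues of every bounded planar Lipschitz domain whose boundary has finite total curvature, and in particular of every bounded convex planar domain.
\end{abstract}

\noindent{\footnotesize{\bf AMS subject classifications.} 37C83, 35P20, 39B22}

\noindent{\footnotesize{\bf Key words.} Ivrii's conjecture; Weyl's conjecture; convex domain; periodic trajectory; approximate differentiability}

\section{Introduction}
This article concerns periodic billiard trajectories and eigenvalue asymptotics in a bounded domain $\Omega\subset\bR^2$ with nonsmooth boundary.
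Let $\lambda_1\le\lambda_2\le\cdots$ be the Dirichlet eigenvalues of the Laplacian in $\Omega$, and let $N(\mu)$ be the number of $j$ with $\lambda_j\le\mu^2$.
Weyl \cite{Weyl} conjectured that
\begin{equation}\label{weyl}
N(\mu)=\frac{|\Omega|}{4\pi}\,\mu^2-\frac{|\partial\Omega|}{4\pi}\,\mu+o(\mu),\qquad \mu\to\infty.
\end{equation}
Ivrii \cite{Ivrii80} proved \eqref{weyl} for smooth domains under the hypothesis
\begin{equation}\label{np}
\text{the periodic points of the billiard form a null subset of }\Omega\times S^1,
\end{equation}
and he conjectured that every smooth Euclidean domain satisfies \eqref{np}.
The planar case of his conjecture was recently proved in \cite{Plane}.

We show that two derivatives are enough, and that they are needed only in an almost everywhere sense.
If \eqref{np} fails in a Lipschitz domain whose boundary is covered, up to a null set, by countably many $C^2$ curves, then there is a smooth domain with an open set of periodic points; see Theorem~\ref{thm1}.
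By \cite{Plane}, it follows that \eqref{np} holds in all such domains; see Theorem~\ref{thm2}.
We then prove \eqref{weyl} when the boundary has finite total curvature; see Theorem~\ref{thm3}.
Both results apply to an arbitrary bounded convex domain, which may have flat pieces, a dense set of corners, or singular curvature; see Section~\ref{sec:apps}.

Before \cite{Plane}, the condition \eqref{np} was known for special classes such as convex analytic domains, polygons and generic smooth domains; see \cite{Gutkin,SV}.
Period three was treated by Rychlik \cite{Rychlik}, Stojanov \cite{Stojanov} and Vorobets \cite{Vorobets}.
Period four, for piecewise $C^4$ boundaries, is due to Glutsyuk and Kudryashov \cite{GK}.
The idea of replacing smooth mirrors by analytic ones appears in \cite{GK} and in the work of Fierobe \cite{Fierobe}, where it is carried out with Pfaffian systems.
A conjecture discussed in \cite{Fierobe} asks for such a reduction for $C^r$ mirrors, with $r$ allowed to depend on the period.
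Theorem~\ref{thm1} gives one in the plane with $r=2$, at the cost of at most doubling the period.
Callis \cite{Callis} constructed smooth convex billiards whose return maps agree with the identity to any prescribed finite order, so no fixed number of derivatives along one trajectory can rule out a periodic family.
On the spectral side, Bronstein and Ivrii \cite{BI,Ivrii03} weaken the smoothness needed for \eqref{weyl} to a condition slightly stronger than $C^1$, while keeping a dynamical hypothesis.
Frank and Larson \cite{FL} proved the analogue of \eqref{weyl} for Riesz means of every positive order in Lipschitz domains.
Theorem~\ref{thm3} reaches the counting function itself.

Three difficulties have to be overcome.
First, periodicity is a functional equation for the curvatures of the mirrors which holds only on a measurable set.
It is a classical idea to gain regularity by averaging a functional equation; see \cite{Jarai,Swiatak}.
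Lemma~\ref{lem:web} achieves this on a set of positive measure.
Second, one mirror may be focused onto another, and the equation then fails to separate their curvatures.
We handle this by an induction over systems of mirrors that form a sharp image.
Third, there is no parametrix for the wave equation near a rough boundary.
We use propagation in one time direction, an idea of Seeley \cite{Seeley} and Ivrii \cite{Ivrii80}, together with narrow beams in the manner of \cite{BB,Ralston}.
We do not treat Neumann eigenvalues, and we do not know whether \eqref{np} holds in every $C^1$ domain.

Section~\ref{sec:pre} fixes notation and defines chains of mirrors.
The theorems are stated in Section~\ref{sec:main}, examples and consequences are given in Section~\ref{sec:apps}, and the proofs occupy Section~\ref{sec:pf}.

\section{Preliminaries}\label{sec:pre}

\subsection{Basic notation}
Throughout, $\Omega\subset\bR^2$ is a bounded Lipschitz domain and $|\partial\Omega|$ is the length of its boundary.
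Null subsets of $\partial\Omega$ are understood with respect to length.
We write $\omega^\perp$ for the rotation of a vector $\omega$ by a right angle.
We identify the nonvertical line $y=ax+b$ with the point $z=(a,b)$.
The measure
\begin{equation}\label{crofton}
(1+a^2)^{-3/2}\,da\,db
\end{equation}
on the space of lines is invariant under isometries and under reflection in a $C^2$ curve.

\subsection{Approximately differentiable functions}
For a measurable set $P\subset\bR^2$, let $\cA(P)$ be the algebra of measurable functions that are approximately differentiable a.e.\ on $P$.
A function belongs to $\cA(P)$ if and only if almost all of $P$ is a countable union of measurable sets on each of which it is Lipschitz; see \cite[3.1.8, 3.1.16]{Federer}.
Derivatives on $P$ are always approximate derivatives.
They obey the usual rules of calculus, and $dg=0$ a.e.\ on $\{g=0\}$.

Let $u$ be $C^1$ with $du\ne0$, so that preimages of null sets are null.
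If a measurable function $g$ of one variable is approximately differentiable at $u(z)$ for a.e.\ $z\in P$, then $g\circ u\in\cA(P)$ and $d(g\circ u)=g'(u)\,du$.
For $f\in C^2(\bR)$ we define $f^{(j+1)}$ to be the approximate derivative of $f^{(j)}$, on the set where it exists.
The existence of these derivatives does not imply a Taylor formula for $f$, and we shall not use one.

\subsection{Billiard trajectories}
A \emph{chord} is an oriented component of the intersection of $\Omega$ with a line.
A \emph{trajectory} is a sequence of chords, each beginning where the previous one ends.
At that point $\partial\Omega$ must have a tangent transversal to both chords, and the law of reflection must hold.
A point $(x,\omega)\in\Omega\times S^1$ is \emph{periodic with period $k$} if the chord through $x$ with direction $\omega$ begins a trajectory of minimal period $k$.

\subsection{Chains of mirrors}\label{sec:chain}
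A \emph{mirror} is the graph of a $C^2$ function.
A \emph{chain of length} $n\ge0$ consists of mirrors $f_0,\dots,f_{n+1}$ and points $A_i=(x_i,f_i(x_i))$, which are $C^1$ functions of $z$ in an open set of lines, with the following properties.
The points $A_i$ and $A_{i+1}$ are distinct, and the line $\ell_i=(a_i,b_i)$ through them is nonvertical and transversal to both mirrors.
We have $\ell_0=z$, and for $1\le l\le n$ the path $A_{l-1}A_lA_{l+1}$ is a ray reflected at the mirror $f_l$.
By the implicit function theorem, any single broken line of this kind belongs to a chain.

With $p=f_l'(x_l)$ we have
\begin{gather}
a_l=\frac{2p-(1-p^2)a_{l-1}}{1-p^2+2pa_{l-1}},\qquad b_l=b_{l-1}+(a_{l-1}-a_l)x_l,\label{refl}\\
dx_l=\frac{x_l\,da_{l-1}+db_{l-1}}{p-a_{l-1}}=\frac{x_l\,da_l+db_l}{p-a_l},\label{dx}
\end{gather}
and whichever expression in \eqref{dx} makes sense for $l=0$ or $l=n+1$ remains valid there.
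Each map $z\mapsto\ell_i$ preserves \eqref{crofton}, so after localization it is a $C^1$ diffeomorphism.
Hence $dx_i\neq0$ and $dx_i\wedge dx_{i+1}\ne0$, and for $i<j$ the mirrors $f_i,\dots,f_j$ form a chain parametrized by $\ell_i$.
We write $\Phi(z)=\ell_n$.

Two indices $i\ne j$ are \emph{conjugate} at $z$ if $dx_i\wedge dx_j=0$ there.
The chain is \emph{admissible} at $z$ if the broken line $A_0\dots A_{n+1}$ has these properties:
\begin{enumerate}[a)]
\item No vertex is an interior point of a side.
\item Two different sides have at most one point in common.
\item If $A_i=A_j$, then $f_i=f_j$ and all sides ending at this point lie on the same side of the tangent.
\end{enumerate}

\section{Main results}\label{sec:main}
Our results on billiards require the following assumption.
\begin{enumerate}[{\bf A1.}]
\item Up to a null set, $\partial\Omega$ is contained in a countable union of $C^2$ curves.
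\end{enumerate}

\begin{theorem}\label{thm1}
Assume A1, and suppose that the points of period $k$ do not form a null set.
Then there is a bounded domain $\Omega'\subset\bR^2$ with $C^\infty$ boundary such that $\Omega'\times S^1$ contains a nonempty open set of points of period at most $2k$.
Their trajectories are reflected on real analytic arcs of $\partial\Omega'$.
\end{theorem}

We combine this with the planar case of Ivrii's conjecture, in its standard formulation.

\begin{theorem}[\cite{Plane}]\label{thm:cited}
Every bounded planar domain with $C^\infty$ boundary satisfies \eqref{np}.
\end{theorem}

\begin{theorem}\label{thm2}
Assume A1. Then the periodic points form a null subset of $\Omega\times S^1$.
\end{theorem}

For the eigenvalue asymptotics we assume that the boundary has finite total curvature.
This implies A1; see Section~\ref{sec:ex}.
\begin{enumerate}
\item[{\bf A2.}] Near each boundary point, after a rigid motion, $\Omega$ is the region above the graph of a Lipschitz function whose derivative has bounded variation.
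\end{enumerate}

\begin{theorem}\label{thm3}
Assume A2. Then the Dirichlet counting function satisfies \eqref{weyl}.
\end{theorem}

\begin{remark}
Theorem~\ref{thm:cited} is quoted from a recent preprint and is not reproved here.
Theorems~\ref{thm2} and~\ref{thm3} depend on it.
Theorem~\ref{thm1} does not, and neither does our proof that A2 and \eqref{np} imply \eqref{weyl}.
\end{remark}

\section{Applications}\label{sec:apps}

\subsection{Examples}\label{sec:ex}
\begin{enumerate}[(1)]
\item Every bounded convex domain satisfies A2, since the derivative of a convex function is monotone.
\item Bounded $C^{1,1}$ domains satisfy A2, and so do Lipschitz domains bounded by finitely many closed $C^2$ arcs. They need not be simply connected.
\item A2 implies A1. Indeed, the function in A2 is a difference of convex functions, and a convex function agrees with a $C^2$ function outside a set of arbitrarily small measure; see \cite{Alberti}.
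\item A Lipschitz boundary that is $C^2$ away from a closed null set satisfies A1, even if its total curvature is infinite.
\end{enumerate}

\subsection{Individual eigenvalues}
Inverting \eqref{weyl}, we find that under A2
\[
\lambda_j=\frac{4\pi}{|\Omega|}\,j+\frac{2\sqrt\pi\,|\partial\Omega|}{|\Omega|^{3/2}}\,\sqrt j+o(\sqrt j).
\]
In particular, in every bounded convex planar domain, the gap $\lambda_{j+1}-\lambda_j$ and the multiplicity of $\lambda_j$ are both $o(\sqrt j)$.

\section{Proofs of main theorems}\label{sec:pf}

\subsection{Proof of Theorem~\ref{thm1}}
We start with the lemma that supplies each new derivative.

\begin{lemma}\label{lem:web}
Let $u_1,\dots,u_m$ be $C^1$ near a measurable set $P\subset\bR^2$, with $du_i\ne0$ and $du_i\wedge du_j\ne0$ on $P$ for $i\ne j$.
Let $g_1,\dots,g_m$ be measurable functions of one variable, and let $F(z,y)$ be a polynomial in $y\in\bR^m$ with coefficients in $\cA(P)$.
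Suppose that for a.e.\ $z\in P$, at the point $y_i=g_i(u_i(z))$,
\[
F=0,\qquad \partial F/\partial y_i\ne0\quad(1\le i\le m).
\]
Then each $g_i$ is approximately differentiable at $u_i(z)$ for a.e.\ $z\in P$.
\end{lemma}

\begin{proof}
We may replace $P$ by the set where the conclusion fails.
It therefore suffices to assume $|P|>0$ and to find measurable sets $G_i$ such that $g_i$ is Lipschitz on $G_i$ and $P\cap\bigcap_iu_i^{-1}(G_i)$ has positive measure.

By Lusin's theorem we may assume that $P$ is compact, that the hypotheses hold everywhere on $P$, and that on $P$ the coefficients of $F$ are Lipschitz and the $g_i\circ u_i$ are continuous.
We set $g_i=0$ outside $u_i(P)$.
Take a density point of $P$ as the origin, and multiply the $g_i$ by constants so that $\partial F/\partial y_i=1$ there.
Let $e_i$ be the unit vector in the direction of $\nabla u_i(0)$.
Below, $C$ and the implicit constants depend only on the $e_i$.

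Let $\delta>0$ be small and let $B$ be the disc $|z|<3$.
After a dilation of $z$ and an affine change of each $u_i$, we have
\[
|B\setminus P|\le\delta^2,\qquad \norm{u_i-e_i\cdot z}_{C^1(B)}\le\delta .
\]
By the mean value theorem we may also arrange that, for some $K<\infty$, we have $|g_i|\le K$ and
\begin{equation}\label{diff}
\Bigl|\sum_j\Delta_j\Bigr|\le\delta\sum_j|\Delta_j|+K|z'-z|,\qquad \Delta_j=g_j(u_j(z'))-g_j(u_j(z)),
\end{equation}
for all $z,z'\in P\cap B$.

Choose $\rho\in(0,\frac12]$ with $|e_i\cdot e_j|\le1-2\rho$ for $i\ne j$, and let $I=[-\rho,\rho]$.
For $|s|\le1$ and $t\in I$, let $\Psi_i(s,t)\in B$ be the point where $u_i=s$ and $e_i^\perp\cdot z=t$.
For $j\ne i$, the function $v=v_{ij}=u_j\circ\Psi_i$ satisfies
\begin{equation}\label{lin}
v(s,t)=\alpha s+\beta t+O(\delta)\ \text{ in }C^1,\qquad \alpha=e_i\cdot e_j,\quad\beta=e_i^\perp\cdot e_j\ne0 .
\end{equation}
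In particular $|v|<1$.
Let $G_i$ be the set of $s\in[-1,1]$ such that $\Psi_i(s,t)\notin P$ only for a set of $t\in I$ of measure at most $\delta$.
By Fubini's theorem, $|[-1,1]\setminus G_i|\le C\delta$.
Hence $P\cap\bigcap_iu_i^{-1}(G_i)$ has positive measure when $\delta$ is small.
Since $\beta\neq0$, it also follows that for \emph{every} $s\in G_i$,
\begin{equation}\label{good}
\Psi_i(s,t)\in P\quad\text{and}\quad v_{ij}(s,t)\in G_j\ \text{ for all }j\ne i,
\end{equation}
except for a set of $t\in I$ of measure at most $C\delta$.

Fix $r>0$ and put
\[
\Lambda=\max_i\sup_{s,s'\in G_i}\frac{|g_i(s')-g_i(s)|}{|s'-s|+r}\le\frac{2K}{r}.
\]
The function $\varphi_j(s)=\min\{K,\inf_{s'\in G_j}(g_j(s')+\Lambda|s-s'|)\}$ is $\Lambda$-Lipschitz and bounded by $K$.
Let $\psi_j=(g_j-\varphi_j)1_{G_j}$, so that $0\le\psi_j\le\Lambda r$.

Take $s,s+h\in G_i$ and $j\ne i$.
By \eqref{lin} and the substitution $\sigma=v(s,t)$,
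\begin{align*}
\int_I\bigl[\varphi_j(v(s+h,t))-\varphi_j(v(s,t))\bigr]dt
&=\frac1{|\beta|}\int_{v(s,I)}\bigl[\varphi_j(\sigma+\alpha h)-\varphi_j(\sigma)\bigr]d\sigma+O(\delta\Lambda|h|)\\
&=O(K|h|+\delta\Lambda|h|).
\end{align*}
Similarly, $\int_I\psi_j(v(s,t))\,dt=|\beta|^{-1}\int_{v(s,I)}\psi_j+O(\delta\Lambda r)$, and the same holds with $s+h$ in place of $s$.
The intervals $v(s,I)$ and $v(s+h,I)$ differ by a set of measure $O(|h|)$, and $\Lambda r\le2K$.
Thus
\[
\int_I\bigl[\psi_j(v(s+h,t))-\psi_j(v(s,t))\bigr]dt=O(K|h|+\delta\Lambda r).
\]
Both integrands are bounded by $C\Lambda(|h|+r)$ for all $t\in I$.

Now apply \eqref{diff} to $z=\Psi_i(s,t)$ and $z'=\Psi_i(s+h,t)$, and integrate over those $t$ for which \eqref{good} holds at both $s$ and $s+h$.
For these $t$, the difference $\Delta_j$ is the sum of the two integrands above, while $\Delta_i=g_i(s+h)-g_i(s)$ does not depend on $t$.
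The omitted $t$ have measure at most $C\delta$.
We obtain
\[
|g_i(s+h)-g_i(s)|\le C\delta\Lambda(|h|+r)+CK|h|.
\]
So $\Lambda\le C\delta\Lambda+CK$, and for small $\delta$ this bounds $\Lambda$ independently of $r$.
Letting $r\to0$ shows that $g_i$ is Lipschitz on $G_i$.
\end{proof}

Consider now a chain of length $n$ and a measurable set $P$ of parameters.
Write $p_l^j=f_l^{(j)}(x_l)$.
Let $\cR_m$ be the real algebra of functions on $P$ generated by $a$, $b$, the $x_l$, the $p_l^j$ with $1\le j\le m$, and the reciprocals of the denominators in \eqref{refl} and \eqref{dx}, where $1\le l\le n$.

\begin{lemma}\label{lem:jets}
Let $m\geq1$, and suppose that $p_l^j$ exists a.e.\ on $P$ for $1\le l\le n$ and $j\le m+1$.
Then $\Phi$ has derivatives of order $m$ on $P$, given by universal expressions in $\cR_{m+1}$.
At a.e.\ $z\in P$ they equal the classical derivatives computed for any smooth mirrors with the same derivatives up to order $m+1$ at the points $x_l(z)$.
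Moreover,
\begin{equation}\label{top}
\frac{\partial}{\partial p_l^{m+1}}D^m\Phi(X_1,\dots,X_m)=dx_l(X_1)\cdots dx_l(X_m)\,D\Phi(W_l),
\end{equation}
where $W_l\ne0$ satisfies $dx_l(W_l)=0$, is independent of $m$, and involves only derivatives of the mirrors of order at most two.
\end{lemma}

\begin{proof}
The rules \eqref{refl}, \eqref{dx} and $dp_l^j=p_l^{j+1}dx_l$ express the derivatives of an element of $\cR_j$ as elements of $\cR_{j+1}$.
They are the same for approximate and for classical derivatives, which gives the first two assertions.
In particular $D^m\Phi$ is symmetric.

It suffices to prove \eqref{top} for smooth mirrors.
Add $c(x-x_l(z))^{m+1}/(m+1)!$ to $f_l$.
For $z'$ at a small distance $\epsilon$ from $z$, the point $A_l(z')$ moves by $O(\epsilon^{m+1})$, and the slope of the mirror there changes by
\[
\frac{c}{m!}\,\bigl(dx_l(z'-z)\bigr)^m+O(\epsilon^{m+1}).
\]
By \eqref{refl}, the line $\ell_l(z')$ changes by this amount times the vector $\frac{2(1+a_l^2)}{1+p^2}(1,-x_l)$, up to $O(\epsilon^{m+1})$.
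Let $W_l$ be the preimage of this vector under $D\ell_l$.
Then \eqref{top} holds, and $dx_l(W_l)=0$ by \eqref{dx}.
\end{proof}

We call the $i$th mirror \emph{tame} on $P$ if the functions $p_i^j$, $j\ge0$, all exist a.e.\ on $P$ and lie in one finitely generated real algebra of measurable functions, modulo null sets.
This property does not depend on the parametrization of the chain, and it passes to subsets of $P$.

\begin{lemma}\label{lem:tame}
If the $i$th mirror is tame on $P$ and $|P|>0$, then for $z$ in a subset of positive measure the series $\sum_jp_i^j(z)(x-x_i(z))^j/j!$ converges near $x_i(z)$.
\end{lemma}

\begin{proof}
In an algebra with $M$ generators, any $M+1$ elements are algebraically dependent.
So there are a nonzero polynomial $Q(y_0,\dots,y_m)$ and a set $P'\subset P$ of positive measure on which $Q(p_i^0,\dots,p_i^m)=0$.
Among all such pairs, choose one with the least $m$, and then with the least degree in $y_m$.
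Then $\partial Q/\partial y_m\ne0$ a.e.\ on $P'$.
Differentiating gives $p_i^{m+1}=R(p_i^0,\dots,p_i^m)$ a.e.\ on $P'$, where $R$ is rational and regular at these values.
Differentiating repeatedly, we see that for a.e.\ $z\in P'$ the numbers $p_i^j(z)$ are the derivatives at $x_i(z)$ of a solution of $y^{(m+1)}=R(y,\dots,y^{(m)})$.
This solution is analytic.
\end{proof}

We call the sum of this series the \emph{analytic replacement} of the mirror at $z$.
In an admissible chain, equal vertices receive the same replacement.

\begin{lemma}\label{lem:real}
Let $\Pi$ be a finite broken line with an analytic arc through each vertex.
Suppose that no vertex is interior to a side, that equal vertices carry the same arc, and that the sides ending at a given point leave the arc transversally and on the same side.
Then some bounded $C^\infty$ domain contains the open sides of $\Pi$ and has these arcs as its boundary near the vertices.
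\end{lemma}

\begin{proof}
Behind each vertex, place a smooth closed topological disc whose boundary contains a neighborhood of the vertex in the arc.
If the discs are small, then they are disjoint and meet $\Pi$ only at the vertices.
Remove them from a large open disc.
\end{proof}

\emph{From now on we suppose that the conclusion of Theorem~\ref{thm1} is false}, and we seek a contradiction.

\begin{lemma}\label{lem:main}
Suppose that a chain of length $n<k$ is admissible, and that $0$ and $n+1$ are conjugate, at every point of a set $P$ of positive measure.
Then all of its $n+2$ mirrors are tame on some subset of positive measure.
\end{lemma}

\begin{proof}
We use induction on $n$.
The case $n=0$ is vacuous, since $dx_0\wedge dx_1\ne0$.
To \emph{shrink} $P$ will mean to pass to a subset of positive measure, which we do finitely many times.

\emph{Step 1: Other conjugate pairs.}
Shrink $P$ so that each pair of indices is conjugate either everywhere or nowhere on $P$.
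For each conjugate pair $i<j$ other than $(0,n+1)$, the induction hypothesis lets us assume that the mirrors $i,\dots,j$ are tame.
If some $l\in\{1,\dots,n\}$ is conjugate to $0$, then it is also conjugate to $n+1$, and we are done.
So assume that there is no such $l$.
Then $x_l-x_0$ and $x_l-x_{n+1}$ have nonzero differentials on $P$, and after removing a null set,
\begin{equation}\label{free}
A_0,\,A_{n+1}\notin\{A_1,\dots,A_n\}\quad\text{on }P.
\end{equation}
Let $J$ be the set of $l\in\{1,\dots,n\}$ that are conjugate to no other index.
The mirrors with $1\le l\le n$ and $l\notin J$ are tame.

\emph{Step 2: Existence of all derivatives.}
For $t,s\in\cA(P)$ put $X=\partial_a-t\partial_b$ and
\[
E_m=s\,D^ma_n(X,\dots,X)+D^mb_n(X,\dots,X).
\]
The field $X$ rotates the line $z$ about its point with abscissa $t$.
We call $(t,s)$ a \emph{focal pair} if a.e.\ on $P$
\[
E_1=0,\qquad Xt=Xs=0,\qquad Xx_l\ne0\quad(1\le l\le n).
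\]
By \eqref{dx} and Step 1, $(x_0,x_{n+1})$ is a focal pair.
For any focal pair we have $XE_m=E_{m+1}$ as soon as the $p_l^{m+2}$ exist.
Also, \eqref{top} gives
\begin{equation}\label{coef}
\partial E_m/\partial p_l^{m+1}=c_l\,(Xx_l)^m,\qquad c_l=(s\,da_n+db_n)(W_l)\ne0 .
\end{equation}
Here $c_l\ne0$ because the kernel of the nonzero form $s\,da_n+db_n$ is spanned by $X$, and $W_l$ is not parallel to $X$.

Suppose that for some $m\geq1$ the $p_l^{m+1}$, $1\le l\le n$, exist and $E_m=0$ a.e.\ on $P$.
This is true for $m=1$.
Then $E_m$ is a polynomial in the $p_l^{m+1}$ with $l\in J$, and its coefficients lie in $\cA(P)$.
By \eqref{coef}, Lemma~\ref{lem:web} applies with $u_l=x_l$ and $g_l=f_l^{(m+1)}$, $l\in J$.
So the $p_l^{m+2}$ exist, and $E_{m+1}=XE_m=0$.
By induction, the algebra $\cR=\bigcup_m\cR_m$ is defined, lies in $\cA(P)$, and is closed under differentiation.
For every focal pair, all $E_m$ vanish a.e.\ on $P$.

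\emph{Step 3: A focal pair with derivatives of all orders.}
For $\tau\in\bR$ let $X_\tau=\partial_a-\tau\partial_b$ and
\[
q(z,\tau)=\det\bigl(D\Phi(X_\tau),\,D^2\Phi(X_\tau,X_\tau)\bigr).
\]
This is a polynomial in $\tau$ of degree at most three with coefficients in $\cR$.
Since $E_1=E_2=0$ for the pair $(x_0,x_{n+1})$, we have $q(z,x_0)=0$.
After shrinking $P$, one of the following cases holds throughout $P$.

\emph{Case A: $q(z,\cdot)\equiv0$.}
For each $z$, at most $n+1$ values of $\tau$ make one of $X_\tau a_n,X_\tau x_1,\dots,X_\tau x_n$ vanish.
After shrinking $P$, we can therefore choose a constant $t$ for which none of them vanishes.
Put $s=-X_tb_n/X_ta_n$.
Then $E_1=0$ and $X_ts=-q(z,t)/(X_ta_n)^2=0$.
So $(t,s)$ is a focal pair with derivatives of all orders.

\emph{Case B: $q(z,\cdot)\not\equiv0$.}
We take $(t,s)=(x_0,x_{n+1})$.
After shrinking $P$, there is a $j$ such that $\tilde q=\partial_\tau^jq$ satisfies $\tilde q(z,x_0)=0\ne\partial_\tau\tilde q(z,x_0)$.
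Then $dx_0=-d_z\tilde q/\partial_\tau\tilde q$.
Since $D\Phi$ is invertible, $E_1=0$ gives $Xa_n\ne0$ and $x_{n+1}=-Xb_n/Xa_n$.
Also $\partial_bx_0$ and $\partial_bx_{n+1}$ do not vanish, because $Xx_0=Xx_{n+1}=0$.
Let $\cB$ be the algebra generated by $\cR$, $x_0$, and the reciprocals of
\[
\partial_\tau\tilde q(z,x_0),\qquad Xa_n,\qquad\partial_bx_0,\qquad\partial_bx_{n+1}.
\]
It lies in $\cA(P)$, is closed under differentiation, and contains $t$ and $s$.
It also contains $p_0^0=ax_0+b$ and $p_{n+1}^0=a_nx_{n+1}+b_n$.
If $i\in\{0,n+1\}$ and $p_i^j\in\cB$, then Lemma~\ref{lem:web} with a single function shows that $p_i^{j+1}$ exists, and $p_i^{j+1}=\partial_bp_i^j/\partial_bx_i$.
Hence
\begin{equation}\label{ends}
p_0^j,\ p_{n+1}^j\in\cB\quad\text{for all }j.
\end{equation}

\emph{Step 4: Finite generation.}
In either case, take the focal pair from Step 3.
For $M>n$ and $0\le j<|J|$, the identity $\partial_b^jE_{M-j}=0$ and \eqref{top} give
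\[
\sum_{l\in J}\Bigl(\frac{\partial_bx_l}{Xx_l}\Bigr)^{j}c_l\,(Xx_l)^M\,p_l^{M+1}=R_{M,j}.
\]
Here $R_{M,j}$ is a polynomial in elements of $\cR_M$, in the $p_l^{M+1}$ with $1\le l\le n$ and $l\notin J$, and in the functions $\partial_b^it$, $\partial_b^is$ with $0\le i<n$.
The ratios $\partial_bx_l/Xx_l$, $l\in J$, are distinct, since no two of these indices are conjugate.
So the Vandermonde matrix on the left is invertible.

It follows that each $p_l^{M+1}$ with $l\in J$ lies in the algebra generated by $\cR_M$ and a finite list of functions that does not depend on $M$.
The list consists of generators for the tame mirrors, the $\partial_b^it$ and $\partial_b^is$ above, the reciprocals of $c_l$ and $Xx_l$, and the entries of the inverse matrix.
By induction on $M$, the algebra $\cR$ is contained in a finitely generated algebra.
Since $p_l^0=a_lx_l+b_l\in\cR$, the mirrors $1,\dots,n$ are tame.
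In Case B, \eqref{ends} shows that the end mirrors are tame as well.

\emph{Step 5: Case A is impossible.}
In Case A, all derivatives of the coefficients of $q$ vanish a.e.\ on $P$.
By Lemmas~\ref{lem:jets} and~\ref{lem:tame}, we can choose $z\in P$ at which the mirrors $1,\dots,n$ have analytic replacements and the resulting map $\tilde\Phi$ satisfies $q\equiv0$ near $z$.
Thus $\tilde\Phi$ maps segments of the $(a,b)$-plane to segments.
By the local fundamental theorem of projective geometry, it is a projective transformation.

Represent a line by $\xi=(a,-1,b)$, and $\tilde\Phi$ by a matrix $T$ with $|\det T|=1$.
The Jacobian of $\tilde\Phi$ has modulus $|(T\xi)_2|^{-3}$, so the invariance of \eqref{crofton} reads
\[
(T\xi)_1^2+(T\xi)_2^2=\xi_1^2+\xi_2^2 .
\]
Hence $\pm T=\left(\begin{smallmatrix}O&0\\ *&1\end{smallmatrix}\right)$ with $O$ orthogonal.
This means that $\tilde\Phi$ is the action on lines of an isometry $g$ of the plane.
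Since $0$ and $n+1$ are conjugate, $D\tilde\Phi$ takes an infinitesimal rotation about $A_0$ to one about $A_{n+1}$.
Therefore $gA_0=A_{n+1}$.

Choose $B\ne A_0$ on $\ell_0$ very close to $A_0$, and let $B'=gB\in\ell_n$.
By admissibility and \eqref{free}, only the first and last sides come near $A_0$ or $A_{n+1}$.
If $A_0=A_{n+1}$, then these two sides lie on different lines.
So no vertex of $BA_1\dots A_nB'$ is interior to a side, and $B$, $B'$ differ from each other and from the other vertices.
Place flat mirrors at $B$ and $B'$, perpendicular to $\ell_0$ and $\ell_n$, and apply Lemma~\ref{lem:real}.

If $\sigma$ is the reflection in the first flat mirror, then $g\sigma g^{-1}$ is the reflection in the second.
A ray that leaves the first flat mirror along a line $\ell$ near $\ell_0$ arrives at the second along $g\ell$ and leaves it along $g\sigma\ell$.
It passes back through the mirrors, returns along $\sigma\ell$, and is reflected into $\ell$.
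We have found an open set of points of period at most $2n+2\le2k$, contrary to our standing assumption.
\end{proof}

We return to $\Omega$.
Rotate the axes so that the tangent to $\partial\Omega$ is vertical only on a null set.
By A1, almost all of $\partial\Omega$ is a countable disjoint union of Borel sets, each contained in a mirror that is tangent to $\partial\Omega$ at every point of the set.
We assign this mirror to the points of the set.
Let $\Gamma$ be any Borel subset of full measure of the union.
A trajectory is \emph{regular} if it is infinite, all its reflection points lie in $\Gamma$, none of its chords is vertical, and no reflection is perpendicular.

\begin{lemma}\label{lem:reg}
Assume A1.
For a.e.\ $(x,\omega)$ the trajectory is regular, and there is $c>0$ such that infinitely many of its chords have length at least $c$ and end at an angle at least $c$ with $\partial\Omega$.
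The closures of two chords of a regular trajectory have at most one common point, unless the trajectory is periodic and their indices differ by a multiple of the period.
\end{lemma}

\begin{proof}
The lines that meet $\partial\Omega\setminus\Gamma$, are vertical, or are tangent or normal to one of the countably many mirrors form a null set.
The line reached after $j$ transversal reflections in $\Gamma$ is given by one of countably many local $C^1$ diffeomorphisms that preserve \eqref{crofton}.
By induction on $j$, almost every trajectory is regular.
The map taking a chord to the next one is injective and preserves a measure that is finite by Crofton's formula.
So Poincar\'e's recurrence theorem gives the statement about $c$.

Two chords whose closures share two points coincide as sets.
If they have the same orientation, then the trajectory is periodic, by injectivity.
If the $i$th chord is the reverse of the $j$th, $i<j$, then the $(i+1)$th is the reverse of the $(j-1)$th, and so on.
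This ends with a perpendicular reflection, which is excluded.
\end{proof}

Every regular trajectory of period $k$, with vertices $A_0,\dots,A_k=A_0$ and $A_{k+1}=A_1$, belongs to a chain of length $k$, and countably many chains suffice.
By Lemma~\ref{lem:reg}, the part $A_0\dots A_k$ is admissible.
So for one of these chains, the Borel set $P$ where $A_k=A_0$, $\ell_k=z$, and $A_0\dots A_k$ is admissible has positive measure.
We have $dx_k=dx_0$ a.e.\ on $P$.
By Lemma~\ref{lem:main} with $n=k-1$, the mirrors $1,\dots,k$ are tame on a subset of positive measure.
Almost everywhere on this subset, all derivatives of $\ell_k(z)-z$ vanish.

By Lemmas~\ref{lem:jets} and~\ref{lem:tame}, there is $z\in P$ at which these mirrors have analytic replacements for which $\ell_k$ is the identity near $z$.
Lemma~\ref{lem:real} now gives a smooth domain with an open set of points of period at most $k$.
This contradiction proves the theorem.
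\hfill\qedsymbol

\subsection{Proof of Theorem~\ref{thm2}}
By Theorem~\ref{thm:cited}, the domain $\Omega'$ of Theorem~\ref{thm1} cannot exist.
So the points of period $k$ form a null set for every $k$.
\hfill\qedsymbol

\subsection{Proof of Theorem~\ref{thm3}}
From here on, $x$ denotes a point of $\bR^2$, and the notation for chains is no longer in force.
Let $d(x)=\dist(x,\partial\Omega)$.
Let $H$ be the Dirichlet realization of $-\Delta$ in $\Omega$, with orthonormal eigenfunctions $u_j$, and let $H_0=-\Delta$ in $\bR^2$.
Unmarked norms are $L^2$ norms.
Put
\[
e_\mu(x)=\sum_{\lambda_j\le\mu^2}|u_j(x)|^2,\qquad r_\mu=e_\mu-\frac{\mu^2}{4\pi}.
\]
We must show that $\mu^{-1}\int_\Omega r_\mu\to-|\partial\Omega|/4\pi$.

Take a Whitney partition of unity $\sum_Q\chi_Q^2=1$ in $\Omega$.
Each $\chi_Q$ is real and supported in a closed disc $Q\subset\Omega$ whose radius $\delta_Q$ is a power of $2$ comparable to $\dist(Q,\partial\Omega)$.
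The discs have bounded overlap, and $|D^j\chi_Q|\le C_j\delta_Q^{-j}$.
At most $C/\delta$ of the discs have radius $\delta$.
For large $K$ and small $\delta_0$, we split the sum as $\chi_1+\chi_2+\chi_3$ according to
\[
\delta_Q<K/\mu,\qquad K/\mu\le\delta_Q<\delta_0,\qquad\delta_Q\ge\delta_0 .
\]
The theorem follows from the next three lemmas, by letting $\mu\to\infty$ and then $K\to\infty$ and $\delta_0\to0$.

\begin{lemma}
We have $\limsup_{\mu\to\infty}\bigl|\mu^{-1}\int\chi_1r_\mu+|\partial\Omega|/4\pi\bigr|\le CK^{-1/2}$.
\end{lemma}

\begin{proof}
In a half-plane, the method of images gives $r_\mu=-\mu^2h(\mu d)$, where $h(s)=J_1(2s)/(4\pi s)$ and $J_1$ is the Bessel function.
We have $\int_0^\infty h=1/4\pi$ and $|h(s)|\le C(1+s)^{-3/2}$.

Let $\partial\Omega$ be locally the graph of $F$, and let $F$ be differentiable at $x_1$.
Fix $\tau>0$ and put $x=(x_1,F(x_1)+\tau/\mu)$.
The boundaries of the domains $\mu(\Omega-x)$ converge locally uniformly, as graphs, to a line at distance $s=\tau(1+F'(x_1)^2)^{-1/2}$ from the origin.
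Dirichlet heat kernels are monotone in the domain and bounded by the free Gaussian kernel.
By the maximum principle, intersecting a domain with a large disc about the origin changes its heat kernel at the origin, at a fixed time, by a uniformly small amount.
So the heat kernels of the dilated domains converge at the origin to that of the half-plane.
The continuity theorem for Laplace transforms gives $\mu^{-2}r_\mu(x)\to-h(s)$.

The Gaussian bound at time $\mu^{-2}$ also gives $|r_\mu|\le C\mu^2$.
By dominated convergence in $(x_1,\tau)$, for every fixed $L$,
\[
\int_{d<L/\mu}|r_\mu+\mu^2h(\mu d)|=o(\mu),\qquad\mu\int_{d<L/\mu}h(\mu d)\to|\partial\Omega|\int_0^Lh .
\]
Finally, $\chi_1=1$ where $d<cK/\mu$, and $\chi_1=0$ where $d>CK/\mu$.
The decay of $h$ gives the claim.
\end{proof}

\begin{lemma}
We have $\bigl|\int\chi_2r_\mu\bigr|\le C\mu\,(K^{-1/4}+\delta_0^{1/4})$.
\end{lemma}

\begin{proof}
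Fix $Q$ with radius $\delta\in[K/\mu,\delta_0)$.
For $\xi=\kappa\omega$, with $\kappa>0$ and $\omega\in S^1$, let $\phi=\chi_Qe^{i\xi\cdot x}$.
Let $m(\lambda)=\ip{1_{(-\infty,\lambda]}(H)\phi,\phi}$, and define $m_0$ in the same way using $H_0$.
By Plancherel's theorem,
\begin{equation}\label{planch}
\int\chi_Q^2r_\mu=\frac1{4\pi^2}\int D(\xi)\,d\xi,\qquad D(\xi)=m(\mu^2)-m_0(\mu^2).
\end{equation}
We have $\norm{(\Delta+\kappa^2)^2\phi}\le C\delta^{-1}(\kappa+\mu)^2$.
Put $\tau=\delta|\kappa-\mu|$.
By Chebyshev's inequality, $m(\mu^2)$ and $m_0(\mu^2)$ are both within $C\delta^2\tau^{-4}$ of $\norm\phi^21_{\kappa<\mu}$.
Thus
\begin{equation}\label{cheb}
|D(\xi)|\le C\delta^2\min(1,\tau^{-4}).
\end{equation}

Call $\omega$ \emph{free} if $Q+s\omega\subset\Omega$ for all $s\in[0,\delta^{1/2}]$, or for all $s\in[-\delta^{1/2},0]$.
Suppose that $\omega$ is free and $\kappa\ge\mu/2$.
Put
\[
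\epsilon=\max\{\delta^{1/2},(\mu\delta)^{-1/2}\},\qquad T=\frac{\delta}{2\kappa\epsilon},\qquad\psi_t=\chi_Q(x-2t\xi)\,e^{i\xi\cdot x-it\kappa^2}.
\]
Then $\norm{(i\partial_t+\Delta)\psi_t}=\norm{\Delta\chi_Q}\le C/\delta$, and $\psi_t$ is supported in $\Omega$ for $t\in[0,T]$ or for $t\in[-T,0]$.
On this interval Duhamel's formula gives
\[
|\ip{e^{-itH}\phi,\phi}-\ip{\psi_t,\phi}|\le C|t|,
\]
and complex conjugation extends the bound to $|t|\le T$.

The function $\ip{\psi_t,\phi}$ is the Fourier transform of the image of $(2\pi)^{-2}|\hat\chi_Q(\eta)|^2d\eta$ under $\eta\mapsto\kappa^2+2\xi\cdot\eta$.
This measure has density at most $C\delta^3/\kappa$.
Esseen's inequality \cite[XVI.3]{Feller} states that if two measures $\nu_1,\nu_2$ on $\bR$ have the same finite mass, and $\nu_2$ has density at most $M$, then their distribution functions differ by at most
\[
\frac1\pi\int_{-T}^T|\hat\nu_1-\hat\nu_2|\,\frac{dt}{|t|}+\frac{24M}{\pi T}.
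\]
The same argument applies to $H_0$.
Therefore $|D(\xi)|\le C(T+\delta^3/(\kappa T))\le C\delta^2\epsilon$.
For $\kappa<\mu/2$, this bound already follows from \eqref{cheb}.

We have $\kappa\,d\kappa\le(\mu/\delta)(1+\tau)\,d\tau$ and $\int_0^\infty\min(\epsilon,\tau^{-4})(1+\tau)\,d\tau\le C\epsilon^{1/2}$.
So \eqref{planch} and \eqref{cheb} yield
\begin{equation}\label{oneQ}
\Bigl|\int\chi_Q^2r_\mu\Bigr|\le C\mu\delta\,(\epsilon^{1/2}+\beta_Q),
\end{equation}
where $\beta_Q$ is the measure of the set of directions that are not free.

For small $\delta_0$, the $\delta^{1/2}$-neighborhood of $Q$ lies in one of finitely many charts given by A2, over an interval $I_Q$ of length $4\delta^{1/2}$.
Let $F$ be the function of this chart.
If the slope of $\omega$ is not between the essential infimum and supremum of $F'$ on $I_Q$, then $x_2-F(x_1)$ increases along $\omega$ or along $-\omega$, so $\omega$ is free.
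Hence $\beta_Q\le2\operatorname{Var}_{I_Q}F'$.
A point belongs to at most $C\delta^{-1/2}$ of the intervals $I_Q$ with $\delta_Q=\delta$, so $\sum_{\delta_Q=\delta}\delta\beta_Q\le C\delta^{1/2}$.
By \eqref{oneQ}, the discs of radius $\delta$ contribute at most $C\mu(\delta^{1/4}+(\mu\delta)^{-1/4})$.
Summing over dyadic $\delta$ finishes the proof.
\end{proof}

\begin{lemma}
For every nonnegative $\chi\in C_c^\infty(\Omega)$, we have $\int\chi r_\mu=o(\mu)$.
\end{lemma}

\begin{proof}
Fix $\zeta$ with $\eta=\im\zeta>0$, and put
\[
z=\mu^2+2\mu\zeta,\qquad w=\mu^{-1/2},\qquad G=(H-z)^{-1},\qquad G_0=(H_0-z)^{-1}.
\]
Constants may depend on $\zeta$ and $\chi$, and $\mu$ is large.
Note that $\norm G+\norm{G_0}\le C/\mu$.

\emph{Step 1: Resolvent bounds.}
Let $\phi,\phi'$ have norm one and be supported in a disc of radius $w$ centered in $\supp\chi$.
We claim that
\begin{gather}
\mu\norm{G_0\phi}+\mu\norm{G\phi}+\norm{\partial_\nu G\phi}_{L^2(\partial\Omega)}\le Cw^{1/2},\label{res1}\\
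|\ip{(G-G_0)\phi,\phi'}|\le Cw/\mu .\label{res2}
\end{gather}
By complex conjugation, \eqref{res1} will also hold for the adjoints.

The integral of $|\hat\phi|^2$ over any circle is at most $Cw$.
To see this, split the circle into four graphs of bounded slope, and use the Cauchy--Schwarz inequality in one variable and Plancherel's theorem in the other.
Since $|\kappa^2-z|\ge c(\kappa+\mu)(1+|\kappa-\mu|)$ for $\kappa>0$, we get $\mu\norm{G_0\phi}+\norm{\nabla G_0\phi}\le Cw^{1/2}$.
Take $\psi\in C_c^\infty(\Omega)$ equal to $1$ near $\supp\chi$.
Then
\[
G\phi=\psi G_0\phi+Gf,\qquad f=[\Delta,\psi]G_0\phi,\qquad\norm f\le Cw^{1/2}.
\]
The function $u=Gf$ satisfies $\mu\norm u+\norm{\nabla u}\le C\norm f$.

In a Lipschitz domain, $\partial_\nu u$ belongs to $L^2(\partial\Omega)$ and Rellich's identity holds; see \cite[Chapter 5]{Necas}.
For a smooth vector field $Z$ with $Z\cdot\nu\ge1$ on $\partial\Omega$, it gives
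\[
\int_{\partial\Omega}|\partial_\nu u|^2\le2\operatorname{Re}\int_\Omega\Delta u\;Z\cdot\nabla\bar u+C\norm{\nabla u}^2 .
\]
Substitute $\Delta u=-f-2\mu\zeta u-\mu^2u$ and integrate the last term by parts.
The right side is then at most $C\norm f^2$, which proves \eqref{res1}.
Since $\ip{(G-G_0)\phi,\phi'}=\ip{f,G^*\phi'}$, we also get \eqref{res2}.

\emph{Step 2: Wave packets.}
Fix a real radial $W\in C_c^\infty$, supported in the unit disc, with $\norm W=1$.
For $x\in\supp\chi$ let
\[
\phi(y)=w^{-1}W\bigl((y-x)/w\bigr)e^{i\xi\cdot(y-x)},\qquad\xi=(\mu+\tau/w)\,\omega,\qquad\tau>-\mu w .
\]
The operator $G-G_0$ annihilates $(\Delta+z)\varphi$ for $\varphi\in C_c^\infty(\Omega)$.
So in $(G-G_0)\phi$ we may replace $\phi$ by $(|\xi|^2-z)^{-3}(\Delta+|\xi|^2)^3\phi$, whose norm is at most $C|\tau|^{-3}$ for $|\tau|\ge1$.
By \eqref{res2},
\begin{equation}\label{dom}
|\ip{(G-G_0)\phi,\phi}|\le C(w/\mu)(1+|\tau|)^{-3}.
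\end{equation}
We claim that for a.e.\ $(x,\omega)$ and every fixed $\tau$,
\begin{equation}\label{point}
\ip{(G-G_0)\phi,\phi}=o(w/\mu).
\end{equation}

A function of bounded variation is differentiable a.e.
So we may choose $\Gamma$ such that, near each $A\in\Gamma$, the boundary has a graph parametrization
\begin{equation}\label{taylor}
y(\sigma)=A+\sigma\mathbf t+\sigma^2\mathbf q+o(\sigma^2),\qquad|\mathbf t|=1,\quad|y'|\le C .
\end{equation}
By Theorem~\ref{thm2} and Lemma~\ref{lem:reg}, almost every chord meets the later chords of its trajectory in only countably many points.
Hence, for a.e.\ $(x,\omega)$, the trajectory has the properties in Lemma~\ref{lem:reg} and never returns to $x$.
Fix such a point.
Let $S_0,S_1,\dots$ be the successive segments of the trajectory, with $S_0$ starting at $x$.

\emph{Step 3: Beams and the proof of \eqref{point}.}
Along $S_j$ we use orthonormal coordinates $(s,r)$, with the origin at its initial point and the $s$-axis along it.
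For a Schwartz function $\alpha$, let $a(s,\rho)$ solve $2ia_s+a_{\rho\rho}=0$ with $a(0,\cdot)=\alpha$.
The \emph{beam with profile} $\alpha$ is $b=e^{i(\mu+\zeta)s}a(s,r/w)$.
It satisfies
\begin{equation}\label{beam}
(\Delta+z)b=e^{i(\mu+\zeta)s}(a_{ss}+2i\zeta a_s-\zeta^2a)=O(w^{1/2})\quad\text{in }L^2(\{s>-1\}).
\end{equation}

For $S_0$, put $\Theta(\sigma,\rho)=W(\sigma,\rho)e^{i\tau\sigma}$, so that $\phi=w^{-1}\Theta(s/w,r/w)e^{i\mu s}$.
We use the profile $\alpha_0=\int\Theta(\sigma,\cdot)\,d\sigma$.
Take a smooth function $\vartheta$ equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$, and let
\[
b_0=e^{i(\mu+\zeta)s}\Bigl[\int_{-\infty}^{s/w}\Theta(\sigma,r/w)\,d\sigma+\vartheta(s/w)\bigl(a(s,r/w)-\alpha_0(r/w)\bigr)\Bigr].
\]
This vanishes for $s\le-w$ and equals the beam for $s\ge w$.
For $|s|\le w$, the bracket has $s$-derivative $w^{-1}\Theta+O(1)$ and Laplacian $O(\mu)$, with rapid decay in $r/w$.
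Together with \eqref{beam}, this shows that $v_0=ib_0/(2\mu)$ satisfies
\[
\norm{(-\Delta-z)v_0-\phi}_{L^2(\bR^2)}=O(w).
\]
Pairing with $G_0^*\phi$ and using \eqref{res1}, we get
\begin{equation}\label{v0}
\ip{v_0,\phi}=\ip{G_0\phi,\phi}+o(w/\mu).
\end{equation}

Suppose that $b_j$ has been defined.
Let $S_j$ have direction $\omega_j$, length $l_j$ and end point $A$.
By \eqref{taylor}, transversality and dominated convergence, on a small arc about $A$ we have
\begin{equation}\label{trace}
b_j(y(w\sigma))=\gamma_j\,e^{i\mu w\sigma\,\omega_j\cdot\mathbf t}\Bigl[e^{-\eta l_j}e^{i\sigma^2\omega_j\cdot\mathbf q}\,a(l_j,\sigma\,\omega_j^\perp\cdot\mathbf t)+o(1)\Bigr].
\end{equation}
Here $\gamma_j$ is a constant of modulus one, depending on $\mu$, and $o(1)$ is meant in $L^2(d\sigma)$.
In the same way, a beam along $S_{j+1}$ with profile $\alpha_{j+1}$ has the boundary values
\[
e^{i\mu w\sigma\,\omega_{j+1}\cdot\mathbf t}\Bigl[e^{i\sigma^2\omega_{j+1}\cdot\mathbf q}\,\alpha_{j+1}(\sigma\,\omega_{j+1}^\perp\cdot\mathbf t)+o(1)\Bigr].
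\]
The law of reflection gives $\omega_{j+1}\cdot\mathbf t=\omega_j\cdot\mathbf t$.
Choose $\alpha_{j+1}$ so that the leading terms in the two brackets agree, and let $b_{j+1}$ be $-\gamma_j$ times this beam.
Then $b_j+b_{j+1}$ has $L^2$ norm $o(w^{1/2})$ on the arc.
The profile $\alpha_{j+1}$ is a Schwartz function independent of $\mu$, and $\norm{\alpha_{j+1}}=e^{-\eta l_j}\norm{\alpha_j}$.

Fix $J$ such that $S_J$ ends at an angle at least $c$, with $c$ as in Lemma~\ref{lem:reg}.
For $j\le J$, take a cutoff $\psi_j$, independent of $\mu$, that equals $1$ near $S_j$ and is supported in a small neighborhood of $S_j$.
For $j\ge1$ we can require that $\psi_j$ vanish near $x$.
The axis of $S_j$ leaves $\overline\Omega$ at each reflection point, so in $\Omega$ the terms containing derivatives of $\psi_j$ are smaller than any power of $w$.
Thus $v=\frac i{2\mu}\sum_{j\le J}\psi_jb_j$ satisfies
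\[
\norm{(-\Delta-z)v-\phi}_{L^2(\Omega)}=O(w),\qquad\norm v_{L^2(\partial\Omega)}\le\frac{w^{1/2}}\mu\bigl(C'e^{-\eta(l_0+\dots+l_J)}+o(1)\bigr),
\]
where the last term comes from \eqref{trace} with $j=J$, and $C'$ does not depend on $J$.

Let $u=G^*\phi$. Green's formula gives
\[
\ip{v,\phi}-\ip{G\phi,\phi}=\ip{(-\Delta-z)v-\phi,u}-\int_{\partial\Omega}v\,\overline{\partial_\nu u}.
\]
Moreover $\ip{v,\phi}=\ip{v_0,\phi}$ for large $\mu$.
By \eqref{res1} and \eqref{v0},
\[
\limsup_{\mu\to\infty}\frac\mu w\,|\ip{(G-G_0)\phi,\phi}|\le CC'e^{-\eta(l_0+\dots+l_J)}.
\]
By Lemma~\ref{lem:reg}, we may take $J$ arbitrarily large, and $\sum_jl_j=\infty$.
This proves \eqref{point}.

\emph{Step 4: A Tauberian argument.}
Since $d\xi\le(\mu/w)(1+|\tau|)\,d\tau\,d\omega$, it follows from \eqref{dom}, \eqref{point} and dominated convergence that
\begin{equation}\label{avg}
\iint\chi(x)\,\im\ip{(G-G_0)\phi,\phi}\,dx\,d\xi\to0 .
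\end{equation}
For $\lambda\ge0$, let $n(\lambda)=\int\chi e_{\sqrt\lambda}$ and $n_0(\lambda)=\frac\lambda{4\pi}\int\chi$.
We claim that
\begin{equation}\label{poisson}
\int_0^\infty\im\frac1{\lambda-z}\,d(n-n_0)(\lambda)\to0 .
\end{equation}
By Plancherel's theorem, \eqref{avg} is exactly this statement with $\chi$ replaced by $\chi_w=\chi*w^{-2}W^2(\cdot/w)$.
We have $|\chi-\chi_w|\le Cw\,\tilde\chi_w$ for a larger cutoff $\tilde\chi$.
Since \eqref{avg} also applies to $\tilde\chi$, and the integral against $dn_0$ is bounded, the replacement causes an error $O(w)$.
This proves \eqref{poisson}.

Let $\sigma_\mu$ and $\sigma_\mu^0$ be the images of $\mu^{-1}dn$ and $\mu^{-1}dn_0$ under $\theta=(\lambda-\mu^2)/(2\mu)$.
Then $\sigma_\mu^0=c_01_{\theta>-\mu/2}\,d\theta$, with $c_0=\frac1{2\pi}\int\chi$.
By \eqref{poisson}, the Poisson integrals of $\sigma_\mu$ converge to the constant $c_0$ at every point $\zeta$ of the upper half-plane.
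Hence $\int(1+\theta^2)^{-1}d\sigma_\mu$ is bounded.
By uniqueness in the Herglotz representation, $\sigma_\mu\to c_0\,d\theta$ vaguely.

Let $\varrho$ be an even Schwartz function with $\int\varrho=1$ whose Fourier transform is supported in $(-d_0,d_0)$, where $d_0=\dist(\supp\chi,\partial\Omega)$.
By finite speed of propagation for the wave equation, $(1_{[-\mu,\mu]}*\varrho)(\sqrt\lambda)$ has the same integral against $dn$ and $dn_0$.
Therefore
\[
\frac1\mu\int\chi r_\mu=\int F_\mu\,d(\sigma_\mu-\sigma_\mu^0),\qquad F_\mu(\theta)=1_{\theta\le0}-(1_{[-\mu,\mu]}*\varrho)\bigl(\sqrt{\mu^2+2\mu\theta}\bigr).
\]
For $\theta\ge-\mu/2$ we have $|F_\mu(\theta)|\le C(1+|\theta|)^{-3}$.
Also, $F_\mu$ converges locally uniformly to $1_{\theta\le0}-\int_\theta^\infty\varrho$, which is continuous except at $0$.
Since the limit measure has no atoms, the last integral tends to zero.
\end{proof}

The function $\chi_3$ belongs to $C_c^\infty(\Omega)$ and does not depend on $\mu$, so the last lemma applies to it.
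This completes the proof of Theorem~\ref{thm3}.
\hfill\qedsymbol

\end{document}
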